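\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[a4paper,total={6.5in,9in}]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title[Minimizing $n$-harmonic maps in every homotopy class]{Minimizing $n$-harmonic maps in every homotopy class on manifolds that are not conformally flat}
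\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed Riemannian manifold of dimension $n\geq5$ which is not locally conformally flat. We prove that every homotopy class of maps from $\Sigma$ into a round sphere, or any compact homogeneous space, of dimension less than $n$ contains a minimizer of the $n$-energy, and that minimizing sequences do not bubble. If the Weyl tensor of $\Sigma$ vanishes nowhere, the target sphere may carry any metric, and there are minimizers of every degree into $(\s^n,h)$ exactly when $h$ is not conformally flat. The reason is that any non-conformal bubble can be positioned so that the Weyl curvature lowers its energy.
\end{abstract}

\maketitle

\section{Introduction}

A sequence that minimizes a conformally invariant energy in a homotopy class can concentrate part of its topology at a point, and its weak limit then leaves the class. The purpose of this article is to show that, in dimension at least five, the Weyl curvature of the domain prevents this for a large family of targets.

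Let $n\geq3$, and let $(\Sigma^n,g)$ and $(\Nc,h)$ be smooth, closed, connected Riemannian manifolds, with $\Nc$ isometrically embedded in $\R^d$. The $n$-energy of $u\in W^{1,n}(\Sigma;\Nc)$ is
\[
E(u)\coloneqq\int_\Sigma|du|_g^n\,d\vol_g ,
\]
and its critical points are the $n$-harmonic maps. Each $u\in W^{1,n}(\Sigma;\Nc)$ has a free homotopy class $[u]\in[\Sigma,\Nc]$, see Section~\ref{sec:classes}. For $\gamma\in[\Sigma,\Nc]$ we set
\[
m(\gamma)\coloneqq\inf\{E(u)\colon [u]=\gamma\}.
\]
When the domain is the round sphere $\s^n$, we write $\mu$ instead of $m$.

\begin{definition}
A map $u\in W^{1,n}(\Sigma;\Nc)$ is minimizing if $E(u)=m([u])$. A bubble is a non-constant minimizing map $\omega\colon\s^n\to\Nc$. It is conformal if $\omega^*h=\frac1n|d\omega|^2g_{\s^n}$.
\end{definition}

Which classes contain a minimizing map? If $\pi_n(\Nc)=0$, all of them do: see Sacks--Uhlenbeck \cite{SaU} for surfaces, and White \cite{White} and Duzaar--Kuwert \cite{DK} for general $n$. Otherwise, a minimizing sequence splits into its weak limit $u$ and finitely many bubbles, and one has the energy identity \cite{DK}
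\begin{equation}\label{eq:identity}
m(\gamma)=E(u)+\sum_{j=1}^{\ell}E(\omega_j).
\end{equation}
For $\Sigma=\s^n$ and $\Nc$ simply connected, it follows that the classes containing a minimizer generate $\pi_n(\Nc)$, see \cite{DK,KNT}. Rivi\`ere \cite{Riv} found infinitely many such classes in $\pi_3(\s^2)$. Detaille--Grzela--Mazowiecka \cite{DGM} extended this to other targets, and obtained minimizers for the Hopf degrees of absolute value at most $6$ in $\pi_3(\s^2)$ and for the Hopf degrees $\pm1$ in $\pi_7(\s^4)$. Min-max $n$-harmonic spheres are constructed in \cite{MMS}. These results concern the round sphere. On a general domain, \eqref{eq:identity} does not even prevent $u$ from being constant.

Martino--Mazowiecka--Rodiac \cite{MMR1} established a weak energy identity for $(n+\alpha)$-harmonic maps with a free boundary. Their aim was to combine it with an energy comparison in order to find $n$-harmonic maps of prescribed topology, and they did so in \cite{MMR2} for degree one on almost round balls. With or without boundary, the obstacle to such a comparison is that for $n\geq3$ the bubbles and their energies are in general unknown. We prove a strict comparison on closed manifolds which uses only that the bubble is not conformal. We therefore consider the condition
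\begin{equation}\label{H}\tag{H}
(\Nc,h)\text{ has no conformal bubble.}
\end{equation}
It holds whenever $\dim\Nc<n$, since the differential of a non-constant conformal map has rank $n$ somewhere. We call $\Nc$ locally homogeneous if the isometry group of its universal cover acts transitively. The main theorem reads as follows.

\begin{theorem}\label{th:main}
Let $n\geq5$ and assume that $(\Sigma^n,g)$ is not locally conformally flat. Let $\Nc$ be locally homogeneous, and assume that $\dim\Nc<n$ or, more generally, that \eqref{H} holds. Then, for every $\gamma\in[\Sigma,\Nc]$,
\begin{enumerate}[label=\alph*)]
\item $\gamma$ contains a minimizing $n$-harmonic map, which is of class $\Cc^1$;
\item every sequence $(u_k)_k$ in $\gamma$ with $E(u_k)\to m(\gamma)$ has a subsequence converging strongly in $W^{1,n}$.
\end{enumerate}
\end{theorem}

For instance, fix any metric on $\s^n$, $n\geq5$, which is not conformally flat, however close to the round one. Then all elements of all the groups $\pi_n(\s^q)$, $q<n$, have minimizing representatives. Part b) applies to the Sacks--Uhlenbeck approximation: by H\"older's inequality, minimizers of the $(n+\alpha)$-energy in $\gamma$ form a minimizing sequence for $E$ as $\alpha\to0^+$. Hence they produce no bubble.

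Spherical targets need no symmetry if the Weyl tensor of $g$ has no zero. This is an open and dense condition on $g$, by transversality, because the bundle of Weyl tensors has rank larger than $n$. Under it, we determine exactly when minimizers of prescribed degree exist.

\begin{theorem}\label{th:spheres}
Let $n\geq5$ and assume that the Weyl tensor of $(\Sigma^n,g)$ vanishes nowhere. Let $\Nc$ be homeomorphic to $\s^q$, with $2\leq q\leq n$, and let $h$ be any metric on $\Nc$.
\begin{enumerate}[label=\alph*)]
\item If $q<n$, or if $q=n$ and $h$ is not locally conformally flat, then the conclusions of Theorem~\ref{th:main} hold.
\item If $q=n$, $h$ is locally conformally flat and $\Sigma$ is oriented, then no map of non-zero degree is minimizing.
\end{enumerate}
\end{theorem}

For general targets we obtain non-trivial minimizers, and dimension four is now included.

\begin{theorem}\label{th:general}
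Let $n\geq4$, assume that $(\Sigma^n,g)$ is not locally conformally flat, and let $\Nc$ satisfy \eqref{H}. Then every weak limit of a minimizing sequence in a non-trivial homotopy class is a non-constant minimizing map.
\end{theorem}

Theorem~\ref{th:spheres} b) shows that \eqref{H} cannot be removed from Theorems~\ref{th:main} and~\ref{th:general}. The next two statements say that it is generic, and that the assumption on $g$ in Theorem~\ref{th:main} cannot be removed either.

\begin{proposition}\label{pr:generic}
For $n\geq3$ and any closed manifold $\Nc$, there is a $\Cc^\infty$-open and dense set of metrics $h$ for which \eqref{H} holds.
\end{proposition}

\begin{proposition}\label{pr:flat}
Let $n\geq4$ and $\Nc=(\R/\Z)\times\s^{n-2}$. If $L$ is a large integer, then some homotopy class of maps from the locally conformally flat manifold $(\R/L\Z)\times\s^{n-1}$ into $\Nc$ contains no minimizer.
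\end{proposition}

Let us describe the proof and the plan of the article. Section~\ref{sec:classes} collects standard facts on homotopy classes. To contradict \eqref{eq:identity}, we glue a bubble $\omega$ back onto $u$ at a small scale $\lambda$. The gluing costs $O(\lambda^{n/2})$. The curvature changes the energy by $-\frac16\lambda^2\Qc_W(\omega)$, where $\Qc_W(\omega)$ pairs the Weyl tensor $W$ with the second moments of the stress tensor of $\omega$. For $n\geq5$ this term dominates (Section~\ref{sec:comparison}). It is linear in $W$, whereas the corresponding term for the radial bubbles in Aubin's work on the Yamabe problem \cite{Aubin} is quadratic.

The main point is to make $\Qc_W(\omega)$ positive without knowing $\omega$. This is done in Section~\ref{sec:bubbles} by using the whole M\"obius group. Averaging over rotations reduces the problem to showing that $\Qc_W(\omega\circ\phi)\neq0$ for some M\"obius map $\phi$. As a function of $\phi(\infty)$, this quantity is the convolution of the stress tensor with an explicit kernel. The Fourier transform shows that these convolutions determine the stress tensor, and the latter vanishes only for conformal maps. Theorems~\ref{th:main} and~\ref{th:general} are proved in Section~\ref{sec:exclusion}, Theorem~\ref{th:spheres} in Section~\ref{sec:spheres}, and Proposition~\ref{pr:flat} in Section~\ref{sec:flat}.

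The idea of rotating a bubble to make an interaction term favourable goes back to Brezis--Coron \cite{BC} and Taubes \cite{Taubes}. Terms pairing the Weyl tensor with a non-radial bubble occur in the blow-up conditions of Premoselli--Robert \cite{PR} for sign-changing solutions of critical scalar equations and, through the stress tensor, in those of Gauvrit \cite{Gauvrit} for Yang--Mills fields. Wang--Zhang \cite{WZ} prove an Aubin-type inequality for the curl operator on manifolds that are not locally conformally flat. The decomposition \eqref{eq:identity} is known, and we reprove it in the form we need. To our knowledge, the non-vanishing result of Section~\ref{sec:bubbles} and the existence theorems above are new.

\subsection*{Open problems}
\begin{enumerate}
\item Does Theorem~\ref{th:main} hold for $n=4$? There the gluing cost and the Weyl term have the same order. Our method gives nothing for $n=3$ or for the round sphere.

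\item For a general target satisfying \eqref{H}, the images of $u$ and $\omega$ may be disjoint. Joining them by a neck costs an energy of order $|\log\lambda|^{1-n}$, which exceeds the Weyl term. Which classes then contain minimizers?

\item Is there an analogue for the free boundary problem of \cite{MMR1}, with the trace-free second fundamental form of the boundary in place of the Weyl tensor?
\end{enumerate}

\subsection*{Notation}
We write $E(u;U)$ for the energy on a set $U$, $B(x,r)$ for geodesic balls, and $B_r$ for the Euclidean ball centred at $0$. For matrices, $A:B=\tr(A^\top B)$ and $|A|^2=A:A$. We identify $\s^n$ conformally with $\R^n\cup\{\infty\}$. M\"obius maps are always orientation-preserving, hence homotopic to the identity. Thus $\omega\circ\phi$ is a bubble in the class $[\omega]$ whenever $\omega$ is a bubble and $\phi$ is a M\"obius map. We fix $\delta>0$ such that the nearest point projection $\Pi$ onto $\Nc$ is smooth on the closed $\delta$-neighbourhood of $\Nc$. Finally, $\Fc$ is a fixed connected component of the orthonormal frame bundle of $\Sigma$. A frame $e\in\Fc$ at a point $x_0$ determines normal coordinates centred at $x_0$.

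\section{Homotopy classes in the absence of concentration}\label{sec:classes}

We first recall the definition of $[u]$ from \cite{SchU,BN}. For $u\in W^{1,n}(\Sigma;\Nc)$, let $\bar u_s(x)$ be the mean of $u$ on $B(x,s)$. For small $s$, Poincar\'e's inequality gives
\[
\dist(\bar u_s(x),\Nc)\leq C(n)\,E(u;B(x,s))^{1/n}.
\]
Fix $\eps_0>0$ with $C(n)(2\eps_0)^{1/n}<\delta$. If $r$ is small and all balls of radius $r$ carry energy at most $2\eps_0$, then the maps $\Pi\circ\bar u_s$, $0<s\leq r$, are well defined, continuous and mutually homotopic. Their class is $[u]$. It is the usual class when $u$ is continuous. The same $\eps_0$ serves for the domain $\s^n$.

\begin{lemma}\label{lem:class}
Let $u_k\rightharpoonup u$ in $W^{1,n}(\Sigma;\Nc)$. Assume that there is $r>0$ such that $E(u_k;B(x,r))\leq2\eps_0$ for all $x\in\Sigma$ and all large $k$. Then $[u_k]=[u]$ for large $k$. In particular, this holds if the convergence is strong.
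\end{lemma}

\begin{proof}
We may take $r$ small. The energy bound passes to $u$, and the means of $u_k$ at scale $r$ converge uniformly to those of $u$, because $u_k\to u$ in $L^1$.
\end{proof}

Smooth maps are strongly dense in $W^{1,n}(\Sigma;\Nc)$ by \cite{SchU}, hence in each class.

\begin{lemma}\label{lem:reg}
A minimizing map $u$ is an $n$-harmonic map of class $\Cc^1$, and it is smooth on $\{du\neq0\}$.
\end{lemma}

\begin{proof}
There is $r>0$ such that $[v]=[u]$ whenever $v=u$ outside a ball $B$ of radius $r$ and $E(v;B)\leq E(u;B)$. Otherwise, letting $r\to0$, we would find maps outside $[u]$ converging strongly to $u$. Hence $u$ minimizes $E$ on small balls among all $\Nc$-valued maps with the same boundary values. When the exponent equals the dimension, such local minimizers have no singular points and have H\"older continuous first derivatives \cite{HL,Luckhaus}; see also \cite{Martino} for gradient estimates on curved domains. Where $du\neq0$, the Euler--Lagrange system is smooth and locally uniformly elliptic, so $u$ is smooth there.
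\end{proof}

The next lemma allows us to cut a map along a sphere.

\begin{lemma}\label{lem:cap}
There are $\eta_0,C>0$, depending only on $n$ and $\Nc$, with the following property. Let $\varphi\colon\s^{n-1}\to\Nc$ be Lipschitz, with $\eta\coloneqq\int_{\s^{n-1}}|d\varphi|^n\leq\eta_0$, and let $y$ be a value of $\varphi$. Then
\[
\hat\varphi(x)\coloneqq\Pi\big(y+|x|(\varphi(x/|x|)-y)\big)
\]
is a Lipschitz extension of $\varphi$ to $B_1$, and $E(\hat\varphi;B_1)\leq C\eta$.
\end{lemma}

\begin{proof}
By Morrey's inequality on $\s^{n-1}$, we have $|\varphi-y|\leq C\eta^{1/n}<\delta$. Hence $\hat\varphi$ is well defined and $|d\hat\varphi(x)|\leq C\big(\eta^{1/n}+|d\varphi|(x/|x|)\big)$.
\end{proof}

We call $\hat\varphi$ the inner cap of $\varphi$. The outer cap is the map $x\mapsto\hat\varphi(x/|x|^2)$ on $\s^n\setminus B_1$, which has the same energy. Caps along $\partial B_\rho$ are defined by scaling.

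We finally describe how spheres are attached. Let $v\colon\Sigma\to\Nc$ and $f\colon\s^n\to\Nc$ be continuous, let $e\in\Fc$ be a frame at $x_0$, and let $c\colon[0,1]\to\Nc$ be a path from $v(x_0)$ to $f(\infty)$. In the coordinates given by $e$, and for small $r$, we define $v\#_{e,c}f$ to be
\begin{itemize}
\item $f$ on $B_r$, identified radially with $\R^n$;
\item $c$, run radially inwards, on $B_{2r}\setminus B_r$;
\item $v$ outside $\overline{B_{2r}}$, where $B_{3r}\setminus\overline{B_{2r}}$ is identified radially with $B_{3r}\setminus\{0\}$.
\end{itemize}
We omit $c$ when it is constant. The class of this map does not depend on $r$, and is unchanged under continuous deformations of $(v,e,c,f)$. For $\gamma\in[\Sigma,\Nc]$ and $\beta\in[\s^n,\Nc]$, we denote by $\gamma\#\beta$ the set of all classes $[v\#_{e,c}f]$ with $v\in\gamma$ and $f\in\beta$.

\begin{lemma}\label{lem:attach}
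Let $\gamma'\in\gamma\#\beta$. For any continuous $v\in\gamma$, $f\in\beta$ and any $e\in\Fc$, there is a path $c$ such that $\gamma'=[v\#_{e,c}f]$.
\end{lemma}

\begin{proof}
Write $\gamma'=[v'\#_{e',c'}f']$. Since $\Fc$ is connected, we can deform $(v',e',f')$ into $(v,e,f)$. During the deformation, we prolong $c'$ by the tracks of its two endpoints.
\end{proof}

\section{The stress tensor of a bubble}\label{sec:bubbles}

This section contains the key result, Proposition~\ref{pr:key}, followed by the proof of Proposition~\ref{pr:generic}. By Lemma~\ref{lem:reg}, a bubble $\omega$ is Lipschitz on the round sphere. On $\R^n$ this gives
\begin{equation}\label{eq:decay}
|d\omega(x)|\leq C(1+|x|)^{-2},\qquad|\omega(x)-\omega(\infty)|\leq C(1+|x|)^{-1}.
\end{equation}
Its stress tensor is
\[
S_\omega\coloneqq|d\omega|^nI-n|d\omega|^{n-2}\,d\omega^\top d\omega .
\]
This field of symmetric $n\times n$ matrices is continuous, trace-free, and bounded by $C(1+|x|)^{-2n}$. It vanishes identically if and only if $\omega$ is conformal. Comparing $\omega$ with the homotopic maps $\omega\circ(\mathrm{id}+tX)$, we obtain
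\begin{equation}\label{eq:div}
\int_{\R^n}S_\omega:dX=0
\end{equation}
for all $X\in\Cc_c^\infty(\R^n;\R^n)$. This remains true when $X$ is a polynomial of degree at most three, since cutting $X$ off at radius $R$ produces an error $O(R^{2-n})$.

An algebraic Weyl tensor is a tensor $W_{ikjl}$ on $\R^n$ which has the symmetries of a curvature tensor and whose traces all vanish. We associate with it
\[
H_W(x)_{ij}\coloneqq\sum_{k,l}W_{ikjl}x_kx_l,\qquad\Qc_W(\omega)\coloneqq\int_{\R^n}S_\omega:H_W .
\]
The entries of $H_W$ are harmonic polynomials, homogeneous of degree two. For $x\neq0$, the matrix $H_W(x)$ belongs to
\[
V_x\coloneqq\{A\in\R^{n\times n}\colon A^\top=A,\ \tr A=0,\ Ax=0\}.
\]
If $W\neq0$ then $H_W\not\equiv0$, because sectional curvatures determine a curvature tensor. The natural action of $\sigma\in O(n)$ on Weyl tensors satisfies $H_{\sigma W}(x)=\sigma H_W(\sigma^{-1}x)\sigma^{-1}$.

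\begin{proposition}\label{pr:key}
Let $n\geq4$ and let $\omega$ be a bubble which is not conformal.
\begin{enumerate}[label=\alph*)]
\item For every algebraic Weyl tensor $W\neq0$, there is a M\"obius map $\phi$ with $\Qc_W(\omega\circ\phi)>0$.
\item If $n\geq5$, the point $\phi(\infty)$ can be chosen independently of $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a M\"obius map $\phi$, write $d\phi=\kappa O$ with $\kappa(x)>0$ and $O(x)\in SO(n)$. Then $S_{\omega\circ\phi}=\kappa^nO^\top(S_\omega\circ\phi)O$, and a change of variables gives
\begin{equation}\label{eq:transform}
\Qc_W(\omega\circ\phi)=\int_{\R^n}S_\omega(y):\big(OH_WO^\top\big)(\phi^{-1}(y))\,dy .
\end{equation}

\noindent\underline{Step 1: Rotations.} For $R\in SO(n)$, formula \eqref{eq:transform} reads $\Qc_W(\omega\circ R)=\Qc_{RW}(\omega)$. For $x\neq0$, the Haar average $\int_{SO(n)}H_{RW}(x)\,dR$ belongs to $V_x$ and commutes with the rotations fixing $x$. It is thus a trace-free multiple of the identity of $x^\perp$, so it vanishes. Hence, for every M\"obius map $\phi$,
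\begin{equation}\label{eq:mean}
\int_{SO(n)}\Qc_W(\omega\circ\phi\circ R)\,dR=0 .
\end{equation}
Assume that a) fails for some $W\neq0$. The integrand in \eqref{eq:mean} is then continuous and non-positive, so
\begin{equation}\label{eq:allzero}
\Qc_W(\omega\circ\phi)=0\quad\text{for every M\"obius map }\phi .
\end{equation}

\noindent\underline{Step 2: Inversions.} Let $a\in\R^n$, and let $\sigma\in O(n)$ with $\det\sigma=-1$. The map $\phi(x)=a+\sigma x/|x|^2$ preserves the orientation. With $z=\phi(x)-a$, we have
\[
\sigma x=\frac{z}{|z|^2},\qquad O(x)=\Big(I-2\frac{z\otimes z}{|z|^2}\Big)\sigma,\qquad\sigma H_W(x)\sigma^{-1}=\frac{H_{\sigma W}(z)}{|z|^4}\eqqcolon K_\sigma(z).
\]
Since $K_\sigma(z)\in V_z$, conjugation by the reflection across $z^\perp$ leaves it unchanged. Therefore \eqref{eq:transform} and \eqref{eq:allzero} give
\begin{equation}\label{eq:convolution}
\int_{\R^n}S_\omega(y):K_\sigma(y-a)\,dy=0\quad\text{for all }a\in\R^n .
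\end{equation}

\noindent\underline{Step 3: Fourier transform.} If $P$ is a harmonic polynomial, homogeneous of degree $j$, and $0<s<n$, then the distributional Fourier transform of $P(x)|x|^{-(n+j-s)}$ is $c_{n,j,s}P(\xi)|\xi|^{-(j+s)}$ with $c_{n,j,s}\neq0$, see \cite[Chapter IV, Theorem 4.1]{SW}. Taking $j=2$ and $s=n-2$, we find
\[
\widehat{K_\sigma}(\xi)=c\,|\xi|^{-n}H_{\sigma W}(\xi),\qquad c\neq0 .
\]
The kernel $K_\sigma$ is even, both $K_\sigma$ and $\widehat{K_\sigma}$ lie in $L^1+L^\infty$, and $S_\omega\in L^1$. We test \eqref{eq:convolution} with $\widehat\psi(a)$, where $\psi$ is any Schwartz function. Fubini's theorem yields $\int(\widehat{S_\omega}:\widehat{K_\sigma})\,\psi=0$. As $\widehat{S_\omega}$ is continuous,
\begin{equation}\label{eq:orth}
\widehat{S_\omega}(\xi):H_{\sigma W}(\xi)=0\quad\text{for all }\xi\neq0\text{ and all }\sigma\in O(n)\setminus SO(n).
\end{equation}

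Fix $\xi\neq0$ and let $V\subset V_\xi$ be the span of these matrices $H_{\sigma W}(\xi)$. We have $V\neq\{0\}$, because $\sigma^{-1}\xi$ runs through a whole sphere and $H_W\not\equiv0$. If $R\in SO(n)$ fixes $\xi$, then $H_{R\sigma W}(\xi)=RH_{\sigma W}(\xi)R^{-1}$. So $V$ is invariant under $SO(\xi^\perp)$. This group acts irreducibly on the space $V_\xi$ of trace-free symmetric endomorphisms of $\xi^\perp$, whence $V=V_\xi$.

On the other hand, \eqref{eq:div} gives $\widehat{S_\omega}(\xi)\xi=0$, so the real and imaginary parts of $\widehat{S_\omega}(\xi)$ belong to $V_\xi$. By \eqref{eq:orth} they vanish. Thus $S_\omega\equiv0$ and $\omega$ is conformal. This contradiction proves a).

\smallskip
\noindent\underline{Step 4: Proof of b).} By a), we can fix $\phi_0$ such that the linear form $W\mapsto\Qc_W(\omega\circ\phi_0)$ is not zero. For $n\geq5$, the group $SO(n)$ acts irreducibly on algebraic Weyl tensors \cite[Chapter 1, G--H]{Besse}, so the orbit of any $W\neq0$ spans this space. Hence the function
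\[
R\mapsto\Qc_W(\omega\circ\phi_0\circ R)=\Qc_{RW}(\omega\circ\phi_0)
\]
is not identically zero. By \eqref{eq:mean} it is positive at some $R$. The map $\phi=\phi_0\circ R$ satisfies $\phi(\infty)=\phi_0(\infty)$.
\end{proof}

We now show that conformal bubbles are exceptional, by counting jets. A result of the same kind for totally geodesic submanifolds is due to Murphy--Wilhelm \cite{MW}.

\begin{proof}[Proof of Proposition~\ref{pr:generic}]
We may assume that $q\coloneqq\dim\Nc\geq n$. Near a point where $d\omega\neq0$, a conformal bubble is a smooth embedding. Its image is minimal: the functional $E-n^{n/2}\,\mathrm{Vol}$ is non-negative and vanishes at $\omega$, so $E$ and $n^{n/2}\,\mathrm{Vol}$ have the same first variation there. Hence $\Nc$ has local coordinates $(x,y)\in\R^n\times\R^{q-n}$ in which $\{y=0\}$ is minimal and $h_{ij}(x,0)=\kappa(x)\delta_{ij}$ for $i,j\leq n$. Given the second property, the first one reads
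\begin{equation}\label{eq:minimal}
\sum_{i\leq n}\partial_bh_{ii}=2\kappa^{1-\frac n2}\sum_{i\leq n}\partial_i\big(\kappa^{\frac n2-1}h_{ib}\big)\quad\text{on }\{y=0\},\qquad n<b\leq q .
\end{equation}

Let $J_r$ be the manifold of $r$-jets at $0\in\R^q$ of Riemannian metrics. Let $Z_r\subset J_r$ consist of the jets for which the trace-free part of $(h_{ij}(x,0))_{i,j\leq n}$ is $O(|x|^{r+1})$ and the mean curvature of $\{y=0\}$ is $O(|x|^r)$. The first condition sets certain Taylor coefficients equal to zero. By \eqref{eq:minimal}, the second one expresses the coefficients of order less than $r$ of $\sum_i\partial_bh_{ii}(x,0)$ as rational functions of those of $h(x,0)$. So $Z_r$ is a semialgebraic submanifold of codimension
\[
\Big(\frac{n(n+1)}2-1\Big)\binom{n+r}{n}+(q-n)\binom{n+r-1}{n}.
\]
The group $G_r$ of $(r+1)$-jets of diffeomorphisms fixing $0$ acts on $J_r$. The jets of diffeomorphisms fixing $\{y=0\}$ pointwise preserve $Z_r$, and form a subgroup of codimension less than $q\binom{n+r+1}{n}$. Subtracting, we see that the closure $Y_r$ of the semialgebraic set $G_r\cdot Z_r$ has codimension at least
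\[
\frac{(n+1)(n-2)}2\,\frac{r^n}{n!}-O(r^{n-1}).
\]
Fix $r$ such that this exceeds $q$. Being $G_r$-invariant, $Y_r$ defines a closed subset of the bundle of $r$-jets of metrics on $\Nc$. Locally, this subset is a finite union of submanifolds of codimension larger than $\dim\Nc$. By Thom's transversality theorem and the compactness of $\Nc$, the metrics whose $r$-jets avoid it form an open and dense set. These metrics satisfy \eqref{H}.
\end{proof}

\section{Two energy comparisons}\label{sec:comparison}

The first comparison is classical, and holds for any attaching path.

\begin{lemma}\label{lem:weak}
If $\gamma'\in\gamma\#\beta$, then $m(\gamma')\leq m(\gamma)+\mu(\beta)$.
\end{lemma}

\begin{proof}
Fix $e\in\Fc$ at a point $x_0$, and smooth maps $v\in\gamma$ and $f\in\beta$. Collapsing a ball of radius $s$ to its centre changes the energy of a smooth map by $O(s^n)$. We may therefore assume that $v$ is constant near $x_0$ and that $f$ is constant near $\infty$. By Lemma~\ref{lem:attach}, $\gamma'=[v\#_{e,c}f]$ for some smooth path $c$. For small $\rho$, this class contains the map equal to
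\[
f(x/\rho^3)\ \text{ on }B_{\rho^2},\qquad c\Big(\frac{\log(\rho/|x|)}{\log(1/\rho)}\Big)\ \text{ on }B_\rho\setminus B_{\rho^2},\qquad v\ \text{ outside }B_\rho .
\]
The annulus carries the energy $O(|\log\rho|^{1-n})$, so the total energy tends to $E(v)+E(f)$ as $\rho\to0$.
\end{proof}

The second comparison is strict, and requires the attaching path to be constant.

\begin{lemma}\label{lem:strict}
Let $n\geq4$, let $u\colon\Sigma\to\Nc$ be Lipschitz, and let $e\in\Fc$ be a frame at $x_0$. Let $W$ be the Weyl tensor of $g$ at $x_0$, written in the frame $e$. Let $\omega$ be a bubble such that
\[
\omega(\infty)=u(x_0)\qquad\text{and}\qquad\Qc_W(\omega)>0 .
\]
If $n\geq5$, or if $u$ is constant, then $m([u\#_e\omega])<E(u)+E(\omega)$.
\end{lemma}

\begin{proof}
We work in the normal coordinates given by $e$. Let $\Lambda$ be the Lipschitz constant of $u$, and let $\lambda,\rho>0$ be such that $\rho$ and $\lambda/\rho$ are small. The constants below do not depend on $\lambda$ and $\rho$.

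\smallskip
\noindent\underline{Step 1: The competitor.} Let $0\leq\chi\leq1$ be a cut-off function with $\chi=0$ on $B_\rho$, $\chi=1$ outside $B_{2\rho}$ and $|d\chi|\leq C/\rho$. We set $w=u$ outside $B_{2\rho}$, and
\[
w(x)\coloneqq\Pi\big(\chi(x)u(x)+(1-\chi(x))\,\omega(x/\lambda)\big)\quad\text{on }B_{2\rho}.
\]
By \eqref{eq:decay}, the values of $\omega(\cdot/\lambda)$ outside $B_\rho$ and those of $u$ on $B_{2\rho}$ all lie within distance $C(\Lambda\rho+\lambda/\rho)$ of $u(x_0)$. Hence $w$ is well defined. These values, and those of $w$ on $B_{2\rho}\setminus B_\rho$, lie in a contractible neighbourhood of $u(x_0)$, so $w$ is homotopic to $u\#_e\omega$. On the annulus we have $|dw|\leq C(\Lambda+\lambda/\rho^2)$, and therefore
\begin{equation}\label{eq:outside}
E(w;\Sigma\setminus B_\rho)\leq E(u)+C(\Lambda\rho)^n+C(\lambda/\rho)^n .
\end{equation}

\noindent\underline{Step 2: The energy in $B_\rho$.} In normal coordinates,
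\[
g(x)=I-\tfrac13M(x)+O(|x|^3),\qquad M(x)_{ij}\coloneqq\sum_{k,l}\mathrm{Rm}_{ikjl}(x_0)\,x_kx_l .
\]
Thus, for every $d\times n$ matrix $A$,
\[
|A|_g^n\sqrt{\det g}=|A|^n-\tfrac16\big(|A|^nI-n|A|^{n-2}A^\top A\big):M(x)+O(|x|^3|A|^n).
\]
We apply this to $w=\omega(\cdot/\lambda)$ and rescale. By \eqref{eq:decay}, the integral $\int_{\R^n}|x|^3|d\omega|^n$ is finite since $n\geq4$, and
\[
\lambda^2\int_{|x|>\rho/\lambda}|x|^2|d\omega|^n\leq C\rho^2(\lambda/\rho)^n .
\]
It follows that
\begin{equation}\label{eq:inside}
E(w;B_\rho)\leq E(\omega)-\frac{\lambda^2}6\int_{\R^n}S_\omega:M+C\lambda^3+C(\lambda/\rho)^n .
\end{equation}

\noindent\underline{Step 3: Only the Weyl tensor contributes.} Let $P$ be the Schouten tensor at $x_0$, so that
\[
\mathrm{Rm}_{ikjl}=W_{ikjl}+P_{ij}\delta_{kl}+P_{kl}\delta_{ij}-P_{il}\delta_{kj}-P_{kj}\delta_{il}.
\]
For the cubic vector field $X(x)\coloneqq|x|^2Px-2(Px\cdot x)\,x$, a direct computation gives
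\[
M=H_W+\tfrac12\big(dX+dX^\top\big)+3(Px\cdot x)\,I .
\]
Since $S_\omega$ is symmetric, trace-free and satisfies \eqref{eq:div}, we get $\int S_\omega:M=\Qc_W(\omega)$. Adding \eqref{eq:outside} and \eqref{eq:inside}, we arrive at
\[
E(w)\leq E(u)+E(\omega)-\frac{\lambda^2}6\Qc_W(\omega)+C\big(\lambda^3+(\Lambda\rho)^n+(\lambda/\rho)^n\big).
\]
If $n\geq5$, we take $\rho=\sqrt\lambda$. If $u$ is constant, then $\Lambda=0$ and we keep $\rho$ fixed. In both cases the last term is $o(\lambda^2)$ as $\lambda\to0$, and the lemma follows.
\end{proof}

\section{Exclusion of the bubbles}\label{sec:exclusion}

We now prove Theorems~\ref{th:main} and~\ref{th:general}. The first two steps hold for all $\Sigma$ and $\Nc$. They give a version of the decomposition of Duzaar--Kuwert \cite{DK}; see also \cite{DVS}. As in \cite{MMR1}, the most concentrated bubble is extracted first.

\subsection{Step 1: Removal of one bubble}

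\begin{claim}\label{cl:one}
Let $u_k\colon\Sigma\to\Nc$ be Lipschitz maps such that $u_k\rightharpoonup u$ in $W^{1,n}$ and $E(u_k)\to E_\infty$. Along a subsequence, one of the following holds:
\begin{enumerate}[label=\arabic*)]
\item $[u_k]=[u]$;
\item there are $\omega\in W^{1,n}(\s^n;\Nc)$ and Lipschitz maps $u_k'\rightharpoonup u$ such that
\[
[u_k]\in[u_k']\#[\omega],\qquad\lim_{k\to\infty}E(u_k')\leq E_\infty-\max\{\eps_0,E(\omega)\}.
\]
\end{enumerate}
\end{claim}

\begin{proof}
Consider the continuous function $\Gamma_k(r)\coloneqq\max_xE(u_k;B(x,r))$. If, for some $r>0$, we have $\Gamma_k(r)\leq\eps_0$ for infinitely many $k$, then Lemma~\ref{lem:class} gives 1). Otherwise there are $r_k\to0$ and $x_k\in\Sigma$ such that
\[
\Gamma_k(r_k)=E(u_k;B(x_k,r_k))=\eps_0 .
\]
Choose a frame $e_k\in\Fc$ at $x_k$, and set $v_k(x)\coloneqq u_k(r_kx)$ in the corresponding coordinates. Along a subsequence, $v_k\rightharpoonup\omega$ in $W^{1,n}_{\mathrm{loc}}(\R^n)$ and $|dv_k|^ndx\rightharpoonup\nu$ as Radon measures. The mass $\theta\coloneqq\nu(\R^n)$ satisfies
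\[
\max\{\eps_0,E(\omega)\}\leq\theta\leq E_\infty .
\]
Since a point has zero $n$-capacity, $\omega\in W^{1,n}(\s^n;\Nc)$.

Let $R_k\to\infty$ so slowly that $R_kr_k\to0$ and that both $E(v_k;B_{R_k})$ and $E(v_k;B_{2R_k})$ tend to $\theta$. By Fubini's theorem there is $\rho_k\in(R_k,2R_k)$ with $\rho_k\int_{\partial B_{\rho_k}}|dv_k|^n\to0$. Lemma~\ref{lem:cap} provides inner and outer caps of $v_k|_{\partial B_{\rho_k}}$, whose energies tend to $0$. Let $u_k'$ be obtained from $u_k$ by putting the rescaled inner cap on $B(x_k,\rho_kr_k)$. Let $f_k\colon\s^n\to\Nc$ be equal to $v_k$ on $B_{\rho_k}$ and to the outer cap elsewhere. Then
\[
u_k'\rightharpoonup u,\qquad E(u_k')\to E_\infty-\theta,\qquad f_k\rightharpoonup\omega,\qquad E(f_k)\to\theta .
\]
Up to a radial reparametrization, $u_k'\#_{e_k}f_k$ is obtained by cutting $u_k$ along $\partial B(x_k,\rho_kr_k)$ and inserting a homotopy followed by its reverse. Hence $[u_k]\in[u_k']\#[f_k]$.

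It remains to check that $[f_k]=[\omega]$ for large $k$. Fix $R$ with $\nu(B_R)>\theta-\eps_0$. For large $k$, we have $E(f_k;\s^n\setminus B_R)\leq2\eps_0$. By the choice of $r_k$, the same bound holds on every Euclidean ball of radius $\frac12$ centred in $\overline{B_R}$. Each spherical ball of a small fixed radius lies in one of these sets, so Lemma~\ref{lem:class} applies on $\s^n$.
\end{proof}

\subsection{Step 2: Decomposition of a minimizing sequence}

\begin{claim}\label{cl:alternative}
Let $(u_k)_k$ be a sequence in $\gamma$ with $E(u_k)\to m(\gamma)$ and $u_k\rightharpoonup u$. Then $u$ is minimizing. Moreover, either $[u]=\gamma$ and $u_k\to u$ strongly in $W^{1,n}$, or there are a bubble $\omega$ and a class $\gamma_1$ such that
\begin{equation}\label{eq:equality}
\gamma_1\in[u]\#[\omega]\qquad\text{and}\qquad m(\gamma_1)=E(u)+E(\omega).
\end{equation}
\end{claim}

\begin{proof}
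By density we may assume that the maps $u_k$ are smooth. We apply Claim~\ref{cl:one} to $(u_k)_k$, then to $(u_k')_k$, and so on. Each occurrence of 2) removes at least $\eps_0$ of energy, so 1) occurs after a finite number $\ell\geq0$ of removals. Fixing one large index in the last subsequence, and numbering the extracted maps in reverse order, we obtain classes
\[
\gamma_0=[u],\quad\gamma_1,\ \dots,\quad\gamma_\ell=\gamma,\qquad\text{with }\gamma_j\in\gamma_{j-1}\#[\omega_j].
\]
Weak lower semicontinuity and Lemma~\ref{lem:weak} give
\[
E(u)+\sum_{j=1}^\ell\max\{\eps_0,E(\omega_j)\}\leq m(\gamma)\leq m([u])+\sum_{j=1}^\ell\mu([\omega_j])\leq E(u)+\sum_{j=1}^\ell E(\omega_j).
\]
All these inequalities are therefore equalities. So $u$ and the maps $\omega_j$ are minimizing, $E(\omega_j)\geq\eps_0$, and \eqref{eq:identity} holds.

If $\ell=0$, then $[u]=\gamma$ and $E(u_k)\to E(u)$. The convergence is then strong, by the uniform convexity of $L^n$. If $\ell\geq1$, Lemma~\ref{lem:weak} gives
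\[
m(\gamma_1)\leq E(u)+E(\omega_1),\qquad m(\gamma)\leq m(\gamma_1)+\sum_{j\geq2}E(\omega_j).
\]
Together with \eqref{eq:identity}, this is \eqref{eq:equality} with $\omega=\omega_1$.
\end{proof}

\subsection{Step 3: Gluing the bubble back}

Assume that $n\geq4$, that $g$ is not locally conformally flat, and that \eqref{H} holds. Suppose that \eqref{eq:equality} occurs. By the Weyl--Schouten theorem there is a point $x_0$ where the Weyl tensor does not vanish. Let $W$ be this tensor, written in a frame $e\in\Fc$ at $x_0$. The bubble $\omega$ is not conformal. By Proposition~\ref{pr:key} a), after composing it with a M\"obius map we have $\Qc_W(\omega)>0$. The maps $u$ and $\omega$ are $\Cc^1$ by Lemma~\ref{lem:reg}, and Lemma~\ref{lem:attach} gives a path $c$ such that
\[
\gamma_1=[u\#_{e,c}\,\omega].
\]
To apply Lemma~\ref{lem:strict}, it remains to remove this path.

\begin{proof}[Proof of Theorem~\ref{th:general}]
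The weak limit $u$ is minimizing by Claim~\ref{cl:alternative}. Suppose that it is constant. Since $\gamma$ is non-trivial, \eqref{eq:equality} occurs. Moving the constant value of $u$ along $c$, we find that $\gamma_1=[u'\#_e\omega]$, where $u'\equiv\omega(\infty)$. Lemma~\ref{lem:strict} yields $m(\gamma_1)<E(\omega)$, which contradicts \eqref{eq:equality}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Every minimizing sequence has a weakly convergent subsequence. By Claim~\ref{cl:alternative} and Lemma~\ref{lem:reg}, it is enough to rule out \eqref{eq:equality}.

Let $\pi\colon\widetilde\Nc\to\Nc$ be the universal cover. Choose lifts $\tilde\omega$ and $\tilde c$ with $\tilde c(1)=\tilde\omega(\infty)$. As $\widetilde\Nc$ is connected and homogeneous, the identity component of its isometry group acts transitively. So there is a path of isometries $(\Theta_t)_{t\in[0,1]}$ with $\Theta_0=\mathrm{id}$ and $\Theta_1(\tilde c(1))=\tilde c(0)$.

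The maps $\omega^t\coloneqq\pi\circ\Theta_t\circ\tilde\omega$ are homotopic to $\omega$ and satisfy $(\omega^t)^*h=\omega^*h$. They are therefore bubbles with the same energy and the same stress tensor as $\omega$, and $\omega^1(\infty)=u(x_0)$. The path $c$ followed by $t\mapsto\omega^t(\infty)$ lifts to a loop in $\widetilde\Nc$, so it is contractible. Hence $\gamma_1=[u\#_e\omega^1]$. Since $n\geq5$, Lemma~\ref{lem:strict} gives $m(\gamma_1)<E(u)+E(\omega)$, which contradicts \eqref{eq:equality}.
\end{proof}

\section{The case of a spherical target: proof of Theorem~\ref{th:spheres}}\label{sec:spheres}

Here surjectivity replaces homogeneity. A continuous map into $\Nc$ which omits a point is null-homotopic, so every non-constant minimizing map is onto.

\begin{proof}[Proof of a)]
We first check \eqref{H}, which is clear for $q<n$. Let $q=n$ and suppose that $\omega$ is a conformal bubble. It is onto and of class $\Cc^1$, so by Sard's theorem $\omega(\{d\omega\neq0\})$ is dense in $\Nc$. On $\{d\omega\neq0\}$, the map $\omega$ is a smooth local conformal diffeomorphism. Thus the Weyl tensor of $h$ vanishes on a dense set, hence everywhere. This contradicts the assumption on $h$.

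As before, it remains to rule out \eqref{eq:equality}. For the trivial class we have $m(\gamma)=0$, and there is nothing to prove. For the other classes, the weak limit $u$ is non-constant by Theorem~\ref{th:general}, so it is onto. Suppose that \eqref{eq:equality} occurs, and let $p\in\s^n$ be the point given by Proposition~\ref{pr:key} b). Choose $x_0\in\Sigma$ with $u(x_0)=\omega(p)$, and a frame $e\in\Fc$ at $x_0$. The Weyl tensor $W$ at $x_0$ is not zero, so there is a M\"obius map $\phi$ with
\[
(\omega\circ\phi)(\infty)=\omega(p)=u(x_0),\qquad\Qc_W(\omega\circ\phi)>0 .
\]
Since $\Nc$ is simply connected, Lemma~\ref{lem:attach} gives $\gamma_1=[u\#_e(\omega\circ\phi)]$. Lemma~\ref{lem:strict} now contradicts \eqref{eq:equality}.
\end{proof}

\begin{proof}[Proof of b)]
This is the classical comparison of energy and volume. By Kuiper's theorem \cite{Kuiper}, a closed, simply connected, locally conformally flat manifold is conformally diffeomorphic to the round sphere. So there are maps $\s^n\to\Nc$ of degrees $\pm1$ with energy $n^{n/2}\vol(\Nc)$. By Hopf's theorem, a class $\gamma\in[\Sigma,\Nc]$ is determined by its degree $D$. Attaching $|D|$ of these maps to a constant, we get $m(\gamma)\leq n^{n/2}|D|\vol(\Nc)$ from Lemma~\ref{lem:weak}.

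On the other hand, $|du|^n\geq n^{n/2}|\det du|$, with equality only where $du$ is conformal or zero. A minimizer of degree $D\neq0$ would therefore be a smooth local conformal diffeomorphism on the non-empty open set $\{du\neq0\}$. The Weyl tensor of $g$ would vanish there, which is excluded.
\end{proof}

\section{A conformally flat domain: proof of Proposition~\ref{pr:flat}}\label{sec:flat}

Let $\Sigma=(\R/L\Z)\times\s^{n-1}$, with coordinate $t$ on the first factor. The constants $c,C>0$ below do not depend on $L$. Recall that $\pi_n(\s^{n-2})=\Z/2\Z$ for $n\geq4$. Let $f$ represent the non-trivial class, and let $\mu_0$ be the infimum of the energy in this class.

Let $\tau\colon\Sigma\to\s^n$ collapse the complement of a ball. The map $f\circ\tau$ is not null-homotopic. Indeed, the top cell of $\s^1\times\s^{n-1}$ is attached by a Whitehead product, whose suspension is trivial. By the Puppe sequence, only the zero element of $\pi_n(\s^{n-2})$ becomes trivial after composition with $\tau$.

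Let $\gamma$ be the class of $(t\bmod1,\,f\circ\tau)$. By Lemma~\ref{lem:weak},
\[
m(\gamma)\leq\vol(\Sigma)+\mu_0 .
\]
Suppose that $u\in\gamma$ is minimizing. We write $u=(t+\varphi\bmod1,\,v)$, where $\varphi\colon\Sigma\to\R$ and $v\colon\Sigma\to\s^{n-2}$ are of class $\Cc^1$ and $v$ is not null-homotopic.

\smallskip
\noindent\underline{Step 1: The two components interact.} For $n\geq4$ and $a,b\geq0$ we have $(a+b)^{n/2}\geq a^{n/2}+b^{n/2}+a^{n/2-1}b$. Moreover, $|dt+d\varphi|^n\geq1+n\,\partial_t\varphi+c|d\varphi|^n$. Distinguishing the cases $|d\varphi|\leq\frac12$ and $|d\varphi|>\frac12$, we deduce that
\[
|du|^n\geq1+n\,\partial_t\varphi+|dv|^n+c|d\varphi|^n+c\min\{1,|dv|^2\}.
\]
Set $F\coloneqq\int_\Sigma\min\{1,|dv|^2\}$, which is positive since $v$ is not constant. Integration gives
\begin{equation}\label{eq:penalty}
E(v)+c\int_\Sigma|d\varphi|^n+cF\leq\mu_0 .
\end{equation}

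\noindent\underline{Step 2: A slice of small energy.} By \cite[Theorem 2.1]{DF}, there are $\eps_1,C>0$, depending on $n$ and $\Nc$, such that a $\Cc^1$ $n$-harmonic map on $B_r$ with energy at most $\eps_1$ satisfies $|du(0)|\leq C/r$. The cylinder is homogeneous and locally conformally flat. So, after adjusting the constants, the same holds on balls of radius $r\leq1$ in $\Sigma$.

We have $|du|^n\leq C_0(1+|d\varphi|^n+|dv|^n)$. Fix $r$ such that balls of radius $r$ have volume at most $\eps_1/(2C_0)$. By \eqref{eq:penalty}, all but at most $C$ of the indices $j\in\Z/L\Z$ satisfy
\[
\int_{[j-1,j+2]\times\s^{n-1}}\big(|d\varphi|^n+|dv|^n\big)\leq\frac{\eps_1}{2C_0}.
\]
For these $j$, we have $|dv|\leq C$ on $[j,j+1]\times\s^{n-1}$, and hence $|dv|^n\leq C\min\{1,|dv|^2\}$ there. For large $L$, there is thus a $t_0$ such that
\[
\int_{\{t_0\}\times\s^{n-1}}|dv|^n\leq\frac{CF}{L}\leq\eta_0 ,
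\]
where $\eta_0$ is the constant of Lemma~\ref{lem:cap} for the target $\s^{n-2}$.

\smallskip
\noindent\underline{Step 3: Conclusion.} We cut $\Sigma$ along this slice. The resulting cylinder is conformal to a Euclidean annulus. Completing $v$ by an inner and an outer cap, we obtain $\tilde v\colon\s^n\to\s^{n-2}$ with $E(\tilde v)\leq E(v)+CF/L$.

Up to homotopy, $v$ is constant on the slice. It then factors through $\s^n$ with its two poles identified, a space which is homotopy equivalent to $\s^n\vee\s^1$. As $\s^{n-2}$ is simply connected, $v$ would be null-homotopic if $\tilde v$ were. Hence $E(\tilde v)\geq\mu_0$, and \eqref{eq:penalty} gives
\[
\mu_0\leq E(v)+\frac{CF}{L}\leq\mu_0-\Big(c-\frac CL\Big)F .
\]
Since $F>0$, this is impossible for large $L$. \qed

\begin{thebibliography}{99}

\bibitem{Aubin}
T.~Aubin.
\newblock \'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire.
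\newblock {\em J. Math. Pures Appl. (9)}, 55:269--296, 1976.

\bibitem{Besse}
A.~L. Besse.
\newblock {\em Einstein manifolds}.
\newblock Springer-Verlag, Berlin, 1987.

\bibitem{BC}
H.~Brezis and J.-M. Coron.
\newblock Large solutions for harmonic maps in two dimensions.
\newblock {\em Comm. Math. Phys.}, 92:203--215, 1983.

\bibitem{BN}
H.~Brezis and L.~Nirenberg.
\newblock Degree theory and BMO. I. Compact manifolds without boundaries.
\newblock {\em Selecta Math. (N.S.)}, 1:197--263, 1995.

\bibitem{DGM}
A.~Detaille, A.~Grzela, and K.~Mazowiecka.
\newblock Existence of minimizing $n$-harmonic maps in homotopy classes by critical exponents.
\newblock arXiv:2506.05060, version of 2026.

\bibitem{DVS}
A.~Detaille and J.~Van~Schaftingen.
\newblock Heterotopic energy for Sobolev mappings.
\newblock arXiv:2506.16204, 2025.

\bibitem{DF}
F.~Duzaar and M.~Fuchs.
\newblock On removable singularities of $p$-harmonic maps.
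\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 7:385--405, 1990.

\bibitem{DK}
F.~Duzaar and E.~Kuwert.
\newblock Minimization of conformally invariant energies in homotopy classes.
\newblock {\em Calc. Var. Partial Differential Equations}, 6:285--313, 1998.

\bibitem{Gauvrit}
M.~Gauvrit.
\newblock Pohozaev identities and bubbling obstruction for Yang--Mills fields in conformal dimension.
\newblock arXiv:2604.21514, 2026.

\bibitem{HL}
R.~Hardt and F.-H. Lin.
\newblock Mappings minimizing the $L^p$ norm of the gradient.
\newblock {\em Comm. Pure Appl. Math.}, 40:555--588, 1987.

\bibitem{KNT}
S.~Kawai, N.~Nakauchi, and H.~Takeuchi.
\newblock On the existence of $n$-harmonic spheres.
\newblock {\em Compositio Math.}, 117:33--43, 1999.

\bibitem{Kuiper}
N.~H. Kuiper.
\newblock On conformally-flat spaces in the large.
\newblock {\em Ann. of Math. (2)}, 50:916--924, 1949.

\bibitem{Luckhaus}
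S.~Luckhaus.
\newblock Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold.
\newblock {\em Indiana Univ. Math. J.}, 37:349--367, 1988.

\bibitem{Martino}
D.~Martino.
\newblock Regularity of unconstrained $p$-harmonic maps from curved domain and application to critical $p$-Laplace systems.
\newblock arXiv:2407.13236, 2024.

\bibitem{MMR1}
D.~Martino, K.~Mazowiecka, and R.~Rodiac.
\newblock A weak energy identity for $(n+\alpha)$-harmonic maps with a free boundary in a sphere.
\newblock arXiv preprint, March 2025.

\bibitem{MMR2}
D.~Martino, K.~Mazowiecka, and R.~Rodiac.
\newblock Min-max $n$-harmonic maps of degree 1 with free-boundary into $\mathbb{S}^{n-1}$ in almost round balls.
\newblock arXiv:2605.28668, 2026.

\bibitem{MMS}
D.~Martino, K.~Mazowiecka, and A.~Schikorra.
\newblock Existence of nontrivial $n$-harmonic maps via min-max methods.
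\newblock arXiv:2601.05700, 2026.

\bibitem{MW}
T.~Murphy and F.~Wilhelm.
\newblock Random manifolds have no totally geodesic submanifolds.
\newblock {\em Michigan Math. J.}, 68:323--335, 2019.

\bibitem{PR}
B.~Premoselli and F.~Robert.
\newblock One-bubble nodal blow-up for asymptotically critical stationary Schr\"odinger-type equations.
\newblock arXiv:2404.16384, 2024.

\bibitem{Riv}
T.~Rivi\`ere.
\newblock Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$.
\newblock {\em Comm. Anal. Geom.}, 6:427--483, 1998.

\bibitem{SaU}
J.~Sacks and K.~Uhlenbeck.
\newblock The existence of minimal immersions of $2$-spheres.
\newblock {\em Ann. of Math. (2)}, 113:1--24, 1981.

\bibitem{SchU}
R.~Schoen and K.~Uhlenbeck.
\newblock Boundary regularity and the Dirichlet problem for harmonic maps.
\newblock {\em J. Differential Geom.}, 18:253--268, 1983.

\bibitem{SW}
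E.~M. Stein and G.~Weiss.
\newblock {\em Introduction to Fourier analysis on Euclidean spaces}.
\newblock Princeton University Press, Princeton, 1971.

\bibitem{Taubes}
C.~H. Taubes.
\newblock Path-connected Yang--Mills moduli spaces.
\newblock {\em J. Differential Geom.}, 19:337--392, 1984.

\bibitem{WZ}
G.~Wang and M.~Zhang.
\newblock The curl-Yamabe problem.
\newblock arXiv:2609.13998, 2026.

\bibitem{White}
B.~White.
\newblock Homotopy classes in Sobolev spaces and the existence of energy minimizing maps.
\newblock {\em Acta Math.}, 160:1--17, 1988.

\end{thebibliography}

\end{document}
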